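\documentclass[10pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\spe}{\operatorname{sp}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ques}[theo]{Question}

\begin{document}
\sloppy
\begin{center}
{\Large \bf Monodromy and displacement of Lagrangian tori\\[3pt] beyond Floer homology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

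\begin{abstract}
We attach to a Lagrangian torus a class in algebraic $K$-theory, built from its holomorphic discs of least area. The class obstructs Hamiltonian displacement and, for monotone tori, restricts the Hamiltonian monodromy. It can be nonzero when Floer homology vanishes. We show that for every monotone torus in $\R^{2n}$, $n\geq 3$, the hypersurface cut out by the disc potential has geometric genus zero; in $\R^6$ it is a union of rational curves. We also find non-displaceable toric fibres whose Floer homology vanishes over every field.
\end{abstract}

\section{Introduction}

Two basic questions about a Lagrangian torus $L$ in a symplectic manifold $(M,\omega)$ are whether a Hamiltonian isotopy can displace it, and how Hamiltonian isotopies that bring it back to itself act on $\Lambda:=H_1(L,\Z)$. These actions form the {\em Hamiltonian monodromy group} $\cH_L$. Yau \cite{Y} used $\cH_L$ to distinguish the Clifford and Chekanov tori \cite{C1} in $\R^4$, and asked for invariants of monotone tori in $\R^{2n}$ and beyond.

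The principal invariant in higher dimensions has turned out to be the {\em potential} $W\in\Z[\Lambda]$, the Laurent polynomial that counts discs of Maslov index 2. Auroux \cite{Au} found infinitely many monotone tori in $\R^6$ with its help. Much less is known about the potential of an {\em arbitrary} torus. The standard tool is Floer homology, which detects the critical points of $W$: a displaceable monotone torus has none \cite{CO,BC}, and $\cH_L$ fixes each of them \cite{ASW}. When there are no critical points, as for every monotone torus in $\R^{2n}$, this says nothing more.

We show that displacement and monodromy are also controlled by the global geometry of the level sets of $W$. Throughout, $M$ is closed or convex at infinity, and $\dim L=n\geq 2$. We assume that $L$ is {\em admissible} (Definition \ref{adm}). Roughly, this means that its discs of least area have Maslov index 2, and that spheres of no greater area have positive Chern number. The {\em leading potential} $W$ counts the discs of least area. Every monotone torus is admissible, and then $W$ is the usual potential. Put
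\[
\T:=\operatorname{Spec}\Z[\Lambda],\qquad Z:=\{(z,z')\in\T\times\T\mid W(z)=W(z')\}.
\]
The scheme $Z$ contains the diagonal $\Delta$, and the graph $\Gamma_g$ of each $g\in GL(\Lambda)$ that preserves $W$. Let $G_0(Z)$ be the Grothendieck group of coherent sheaves on $Z$.

\begin{theo}\label{main}
Let $L$ be admissible with nonconstant leading potential $W$. Let $F\subset(\C^*)^n$ be any smooth fibre of $W$.
\begin{enumerate}
\item If $L$ is displaceable, then $[\cO_\Delta]=0$ in $G_0(Z)$. In particular the intersection form on $H_{n-1}(F,\Z)$ vanishes identically.
\item If $L$ is monotone and $g\in\cH_L$, then $[\cO_{\Gamma_g}]=\det(g)[\cO_\Delta]$ in $G_0(Z)$. In particular $g$ acts as $\det(g)$ on $H_{n-1}(F,\Z)$ modulo the radical of the intersection form.
\end{enumerate}
\end{theo}

We give three applications. The first concerns monotone tori in $\R^{2n}$. Their potentials can be written $W=xf(y_1,\dots,y_{n-1})$, where $x$ has Maslov index 2 and each $y_j$ has Maslov index 0.

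\begin{theo}\label{flat}
Let $L\subset\R^{2n}$ be any monotone Lagrangian torus, and let $V=\{f=0\}\subset(\C^*)^{n-1}$. Then $V$ is smooth, and there are $0$-cycles $\alpha,\beta$ on $V$ with
\begin{equation}\label{dec}
[\Delta_V]=\alpha\times[V]+[V]\times\beta\quad\text{in }CH_{n-2}(V\times V)_\Q.
\end{equation}
For $n=2$, $V$ has at most one point. For $n\geq3$, every component of $V$ has geometric genus zero. In particular, for a monotone torus in $\R^6$, $V$ is a disjoint union of rational curves.
\end{theo}

The two possibilities for $n=2$ are realised by the Chekanov and Clifford tori. The smoothness of $V$ was known; it expresses the vanishing of Floer homology. It does not imply the rest. For instance $x(1+y_1^2+y_2^3)$ has no critical point over any field, but $V$ has genus one, so this is not the potential of a monotone torus in $\R^6$.

The second application is a criterion which involves neither critical points nor the values of the nonzero coefficients.

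\begin{theo}\label{newton}
Let $L$ be admissible. If the origin is an interior point of the Newton polytope of $W$ in $\Lambda\otimes\R$, then $L$ is not displaceable.
\end{theo}

The third concerns toric fibres. Fukaya, Oh, Ohta and Ono \cite{FOOO2} prove non-displaceability by solving a critical point equation, the {\em leading term equation}. McDuff's probes and their extensions \cite{Mc,ABM} displace many of the other fibres, but leave some undecided. We show that the undecided fibres are not all displaceable.

\begin{theo}\label{toric}
Let $X_k=\bP(\cO\oplus\cO(k))\to\C\bP^k$. For suitable toric K\"ahler forms, the Fano manifold $X_2\times X_3$ contains an interval of non-displaceable toric fibres with the following property. The leading potential has no critical point over any field, and this remains so if its coefficients are replaced by arbitrary nonzero scalars. Hence the leading term equation has no solution, and Floer homology vanishes for every rank one local system over every field.
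\end{theo}

Our starting point is Oh's formula $d^2=W(z)-W(z')$ for the Floer differential \cite{O1}. Where the right side is nonzero, $d$ is an invertible matrix, so it has a class in $K_1$. We show that a suitable image of this class can be read off from strips of bounded energy and is unchanged by small Hamiltonian perturbations. Like an Euler characteristic, it then survives isotopies of arbitrarily large energy. No virtual techniques are needed.

Several ingredients have precedents. The Floer complex of a torus is treated as a matrix factorization by Cho, Hong and Lau \cite{CHL}, and the passage from factorizations to modules on a hypersurface is due to Eisenbud \cite{Ei}. Whitehead torsion of unobstructed Floer complexes appears in \cite{Su,AK}. Truncation by energy goes back to Chekanov \cite{C2}, who obtains bounds on displacement energy. Tonkonog and Vianna \cite{TV} prove non-displaceability from discs of least area, under inequalities between the areas. Our use of the diagonal follows Bloch and Srinivas \cite{BS}. We know of no earlier use of the class $[\cO_\Delta]$ as an obstruction in Floer theory.

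The paper is organized as follows. Section \ref{alg} defines the algebraic invariant and proves its stability. Section \ref{floer} applies it to Floer complexes and proves Theorem \ref{main}. Section \ref{ex} contains the applications and some open questions.

\section{Torsion of approximate factorizations}\label{alg}

All base rings $S$ in this section are obtained from a polynomial ring over $\Z$ by inverting one element. They are regular and have $K_0(S)=\Z$. We write $K_1$ additively and $S_w:=S[w^{-1}]$. We use three standard facts, which follow from the fundamental theorem and the localization sequence of $K$-theory \cite[Chapters III and V]{We}.

\begin{enumerate}
\item[(K1)] $K_1(S[u^{\pm1}])=K_1(S)\oplus\Z\cdot[u]$.
\item[(K2)] $K_1(S((t)))=K_1(S[[t]])\oplus\Z\cdot[t]$. Projecting to the first summand and setting $t=0$ defines a homomorphism $\spe:K_1(S((t)))\to K_1(S)$, natural in $S$.
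\item[(K3)] For $0\neq w\in S$ the boundary map $\partial:K_1(S_w)\to G_0(S/w)$ kills the image of $K_1(S)$, and $\partial[w]=[S/w]$. Let $(C_*,d_0)$ be a finite based free complex over $S$ which has a contraction $h$ over $S_w$. Then $\partial$ takes the Whitehead torsion, that is, the class of $d_0+h:C_{\rm odd}\to C_{\rm even}$, to $\sum(-1)^i[H_i(C_*)]$.
\end{enumerate}

\begin{defn}
Fix $0\neq w\in S$ and an integer $m\geq1$. An {\em approximate factorization} of $w$ is a finitely generated based free $S[t]$-module $C=C_{\rm even}\oplus C_{\rm odd}$ with an odd endomorphism $d$ such that
\[
d^2\equiv t^mw\cdot{\rm id}\pmod{t^{m+1}}.
\]
Over $S_w((t))$ the map $d^2$ is invertible. Hence the matrix $A$ of $d:C_{\rm odd}\to C_{\rm even}$ is square and invertible over $S_w((t))$. We define
\[
\tau(C):=\spe[A]\in K_1(S_w),\qquad \kappa(C):=\partial\tau(C)\in G_0(S/w)\big/\Z\cdot[S/w].
\]
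\end{defn}

In the rest of this section $\equiv$ denotes congruence modulo $t^{m+1}$.

\begin{lem}\label{cone}
Reversing the parity of $C$ changes the sign of $\kappa(C)$. If $f:C\to C'$ is an even map of approximate factorizations with $d'f\equiv fd$, then
\[
D=\begin{pmatrix}-d&0\\ f&d'\end{pmatrix}
\]
makes ${\rm Cone}(f):=C[1]\oplus C'$ an approximate factorization, and $\kappa({\rm Cone}(f))=\kappa(C')-\kappa(C)$.
\end{lem}

\begin{proof}
Let $B$ be the matrix of $d:C_{\rm even}\to C_{\rm odd}$, of size $r$. Then $AB=t^mw(1+tE)$ for a matrix $E$ over $S_w[t]$. So $\spe[A]+\spe[B]=r[w]$, which gives the first claim. The congruence for $D^2$ is immediate. The matrix of $D$ from the odd part to the even part is block triangular, with diagonal blocks $-B$ and $A'$. This gives the second claim.
\end{proof}

The next lemma is the key point. A homotopy of low order in $t$ lets us deform $w$ into a free variable.

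\begin{lem}\label{small}
Suppose that $h$ is an odd endomorphism of $C$ with $dh+hd\equiv t^k\cdot{\rm id}$, where $2k<m$. Then $\kappa(C)=0$.
\end{lem}

\begin{proof}
Over $S[u][t]$ put $\tilde d:=d+(u-w)t^{m-k}h$. Since $2(m-k)>m$,
\[
\tilde d^{\,2}\equiv t^mw+(u-w)t^m=t^mu.
\]
So $\tilde d$ is an approximate factorization of $u\in S[u]$. By (K1) its torsion lies in $K_1(S)\oplus\Z\cdot[u]$. The homomorphism $S[u^{\pm1}]\to S_w$, $u\mapsto w$, takes $\tilde d$ to $d$. By naturality, $\tau(C)$ is the sum of a class from $K_1(S)$ and a multiple of $[w]$. Now apply (K3).
\end{proof}

\begin{prop}\label{stable}
Let $C,C'$ be approximate factorizations of $w$. Suppose there are even maps $f:C\to C'$, $f':C'\to C$ and odd endomorphisms $k,k'$ such that
\begin{equation}\label{inter}
d'f\equiv fd,\quad df'\equiv f'd',\quad f'f+dk+kd\equiv t^e,\quad ff'+d'k'+k'd'\equiv t^e.
\end{equation}
If $4e<m$, then $\kappa(C)=\kappa(C')$.
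\end{prop}

\begin{proof}
On ${\rm Cone}(f)$ put
\[
h_0=\begin{pmatrix}-k&f'\\0&k'\end{pmatrix},\qquad N=\begin{pmatrix}0&0\\k'f-fk&0\end{pmatrix}.
\]
Then $Dh_0+h_0D\equiv t^e+N$ and $N^2=0$. Since $D^2$ is congruent to a scalar, $D$ commutes with $Dh_0+h_0D$, and hence with $N$, modulo $t^{m+1}$. So $h:=(t^e-N)h_0$ satisfies $Dh+hD\equiv t^{2e}$. Lemma \ref{small} gives $\kappa({\rm Cone}(f))=0$, and Lemma \ref{cone} finishes the proof.
\end{proof}

\begin{rem}
The bound on $e$ cannot be dropped. Take $S=\Z$, $w=6$, and the rank one factorization with $A=2$ and $B=3t^m$. It is contractible once $t$ is inverted, but $\kappa=[\Z/2]\neq0$. Thus $\kappa$ is not an invariant of the homotopy type over $S[t^{\pm1}]$. This is why it can see more than Floer homology does.
\end{rem}

\begin{lem}\label{comp}
Let $C_*$ be a finite $\Z$-graded based free $S$-module. Let $d_0,d_1$ be endomorphisms of degrees $-1,+1$ with $d_0^2=0$ and $d_0d_1+d_1d_0=w$. Suppose that an approximate factorization $C=C_*[t]$ has
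\[
d=P^{-1}(d_0+t^md_1)P,
\]
where $P$ is a diagonal matrix of powers of $t$. Then $\kappa(C)=\sum(-1)^i[H_i(C_*,d_0)]$.
\end{lem}

\begin{proof}
Since $\spe[t]=0$ we may ignore $P$. We have $(d_0+ud_1)^2=uw+u^2d_1^2$, and $d_1^2$ is nilpotent. So $d_0+ud_1:C_{\rm odd}\to C_{\rm even}$ is invertible over $S_w[u^{\pm1}]$. By (K1) its class is $\beta+j[u]$ with $\beta\in K_1(S_w)$ and $j\in\Z$. Setting $u=t^m$ shows that $\tau(C)=\beta$. Setting $u=w^{-1}$ shows that $\beta-j[w]$ is the Whitehead torsion of $(C_*,d_0)$ over $S_w$, because $w^{-1}d_1$ is a contraction. The claim follows from (K3).
\end{proof}

\section{The diagonal class of a Lagrangian torus}\label{floer}

Almost complex structures are compatible with $\omega$, and of contact type at infinity if $M$ is not closed. Hamiltonians have compact support. We orient $L$ and give it the spin structure of a linear framing. This spin structure is preserved by every diffeomorphism of $L$ \cite[Section 2.1]{ASW}.

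\begin{defn}\label{adm}
The torus $L$ is {\em admissible} if there are an almost complex structure $J$ and a number $a>0$ such that, among nonconstant $J$-holomorphic curves of area at most $a$:
\begin{enumerate}
\item every disc with boundary on $L$ has area $a$ and Maslov index 2;
\item every sphere that meets $L$ has area $a$ and Chern number 1;
\item every sphere has positive Chern number.
\end{enumerate}
\end{defn}

We call $L$ {\em monotone} if $\omega=\frac a2\mu$ on $\pi_2(M,L)$ for some $a>0$, where $\mu$ is the Maslov class. Since $\mu$ is even, a monotone torus is admissible for every $J$.

Fix $J$ and $a$. By (i) and (ii), a nonconstant stable disc of area at most $a$ has area $a$ and Maslov index 2. Choose $\epsilon>0$ so that no stable $J$-holomorphic disc or sphere has area in $(a,a+\epsilon]$. By Gromov compactness, $J$ has a contractible neighbourhood $\mathcal U$ in which (i)--(iii) hold for all curves of area at most $a+\epsilon$.

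Discs of area $a$ are simple, because their area is minimal \cite{La}. For generic $J'\in\mathcal U$ and a class $\beta$ of area $a$ and Maslov index 2, let $n_\beta$ be the signed number of $J'$-holomorphic discs in class $\beta$ whose boundary passes through a generic point of $L$. The usual cobordism argument shows that $n_\beta$ does not depend on these choices. The {\em leading potential} is
\[
W:=\sum_\beta n_\beta z^{\partial\beta}\in\Z[\Lambda].
\]
If $L$ is monotone, $W$ is independent of $J$ and invariant under $\cH_L$. We assume that $W$ is nonconstant, and put
\[
R:=\Z[\Lambda\oplus\Lambda]=\cO(\T\times\T),\qquad w:=W(z)-W(z')\neq0 .
\]
Thus $Z=\operatorname{Spec}R/w$.

Call $H:[0,1]\times M\to\R$ {\em nondegenerate} if its time one map takes $L$ to a torus transverse to $L$. For a generic path $J_s\in\mathcal U$ consider the solutions of
\[
\partial_ru+J_s(\partial_su-X_H)=0,\qquad u:\R\times[0,1]\to M,\quad u(r,0),u(r,1)\in L.
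\]
On the two boundary lines use the rank one local systems of $R$-modules on $L$ with holonomy $z^\gamma$ and $z'^\gamma$ respectively, read along the boundary orientation. Trivialize them at the ends of the Hamiltonian chords. Each solution then has a holonomy ${\rm hol}(u)$, a monomial in $R$.

Let $C(H)$ be the free module on the chords, over the ring of finite sums $\sum c_\lambda q^\lambda$ with $c_\lambda\in R$ and real $\lambda\geq0$. Grade it modulo 2 by the signs of the intersections. Let $d$ count the solutions of index 1 and energy $E(u)\leq a+\epsilon/2$, up to translation, with weight $\pm\,{\rm hol}(u)q^{E(u)}$. The signs are those of \cite[Chapter 8]{FOOO1}. The overall sign of $w$ is a convention and plays no role.

\begin{prop}\label{package}
\begin{enumerate}
\item $d^2=q^aw$ modulo exponents greater than $a+\epsilon/2$.
\item If $H,H'$ are nondegenerate and $|H-H'|\leq\delta$, there are maps $f,f',k,k'$ between and on $C(H)$ and $C(H')$ which satisfy \eqref{inter}, with $q^{2\delta}$ in place of $t^e$, modulo exponents greater than $a$.
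\item There is a nondegenerate $H_0$ for which $d=P^{-1}(d_0+q^ad_1)P$. Here $P$ is a diagonal matrix of powers of $q$, the maps $d_0,d_1$ are as in Lemma \ref{comp}, and the homology of $d_0$ is $\cO_\Delta$, in degree $0$.
\end{enumerate}
If $L$ is monotone, (i) and (ii) hold for generic paths $J_s$ not required to lie in $\mathcal U$.
\end{prop}

\begin{proof}
These are the arguments of monotone Floer theory \cite{O1,O2}, cut off at a fixed energy as in \cite{C2}. The only issue is bubbling. In a sequence of solutions of energy at most $a+\epsilon$, every disc or sphere bubble has Maslov index at least 2, where a sphere has index $2c_1$. So bubbling lowers the index of the remaining broken solution by at least 2. If $L$ is monotone this is true for all almost complex structures.

(i) By transversality, a broken solution has index at least 0, with equality only for a constant strip. Thus there is no bubbling in index 1. In index 2 the only possibility is a constant strip with one bubble of index 2. Spheres of Chern number 1 are simple and sweep out a set of codimension 2 in $[0,1]\times M$. Generically this set misses the graphs of the chords. So the bubble is a disc of area $a$ through an end of the chord. Counting the ends of the one-dimensional moduli spaces gives Oh's formula $d^2=q^a(W(z)-W(z'))$ in the stated range.

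(ii) Define $f$ and $f'$ by continuation along linear homotopies of the Hamiltonians. A continuation solution has a topological energy $E^{\rm top}$, which is additive under breaking, and its energy satisfies $0\leq E\leq E^{\rm top}+\delta$. Weight it by $\pm\,{\rm hol}\cdot q^{E^{\rm top}+\delta}$, and keep the terms of exponent at most $a$. Define $k$ and $k'$ by the usual deformation of the concatenated homotopy to the constant one. For these solutions $0\leq E\leq E^{\rm top}+2\delta$, and we use the exponent $E^{\rm top}+2\delta$. The constant strips at the end of the deformation contribute $q^{2\delta}\cdot{\rm id}$.

All exponents are nonnegative. Hence if a broken solution has total exponent at most $a$, each piece is counted, and the nearby solutions have energy at most $a$. The moduli spaces involved have dimension at most 1, so after bubbling the principal part would lie in a space of negative dimension. Their ends therefore give \eqref{inter}.

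(iii) Pull a Morse function on $L$ back to a Weinstein neighbourhood and cut it off. Let $H_0$ be a small multiple of the result, with oscillation less than $\epsilon/4$, and take $J_s$ close to $J$. The chords are the critical points, graded by their Morse indices $|x|$. With a suitable sign convention, a strip $u$ from $x$ to $y$ is a disc with boundary on $L$ such that
\[
E(u)=\omega(u)+H_0(x)-H_0(y),\qquad {\rm ind}(u)=|x|-|y|+\mu(u).
\]
As $H_0\to0$ and $J_s\to J$, strips of bounded energy converge to stable $J$-holomorphic discs joined by gradient lines. So for small perturbations every strip of energy at most $a+\epsilon/2$ has $(\omega(u),\mu(u))=(0,0)$ or $(a,2)$. These two kinds of strip define $d_0$ and $d_1$, of degrees $-1$ and $+1$. We take $P={\rm diag}(q^{H_0(x)})$. The terms of area $0$ and $a$ in (i) give $d_0^2=0$ and $d_0d_1+d_1d_0=w$.

The strips of area zero stay near $L$ and form the local Floer complex, which computes Morse homology \cite{Fl,O2}. The coefficients are $R$, on which $\gamma\in\Lambda$ acts by $z^\gamma z'^{-\gamma}$. This is a free $\Z[\Lambda]$-module and $L$ is aspherical. So the homology is $R/(z^\gamma-z'^\gamma\mid\gamma\in\Lambda)=\cO_\Delta$, in degree $0$.
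\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be nondegenerate, and fix $0<\delta<a/8$. Join $H_0$ to $H$ by nondegenerate Hamiltonians $H_0,H_1,\dots,H_N=H$ with $|H_i-H_{i+1}|\leq\delta$. Proposition \ref{package} gives finitely many matrices and identities.

We first make the exponents integral. Let $\mathcal E\subset\R$ be the finite set of all exponents occurring in these matrices and identities, together with $0$, $a$, $2\delta$ and $8\delta$. It generates a free abelian group $\Pi$. Approximate the inclusion $\Pi\to\R$ by a homomorphism to $\Q$ and clear denominators. This gives a homomorphism $\nu:\Pi\to\Z$ which is strictly increasing on $\mathcal E$. Substitute $t^{\nu(\lambda)}$ for $q^\lambda$.

Each $C(H_i)$ becomes an approximate factorization of $w$ with $m=\nu(a)$. Consecutive ones satisfy \eqref{inter} with $e=\nu(2\delta)$, and $4e=\nu(8\delta)<m$. By Proposition \ref{stable} and Lemma \ref{comp},
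\begin{equation}\label{const}
\kappa(C(H))=\kappa(C(H_0))=[\cO_\Delta]\quad\text{in }G_0(Z)/\Z\cdot[\cO_Z].
\end{equation}

If $H$ displaces $L$, then $C(H)=0$. So $[\cO_\Delta]$ is a multiple of $[\cO_Z]$.

Now let $L$ be monotone, and let $\phi_s$ be a Hamiltonian isotopy with $\phi_0={\rm id}$ and $\phi_1(L)=L$. Let $\psi_s$ be the flow of $H_0$, and let $H$ generate $\phi_s\psi_s$. The substitution $u(r,s)\mapsto\phi_s^{-1}u(r,s)$ preserves energy and index. It takes solutions for $(H,J_s)$ to solutions for $(H_0,\phi_s^*J_s)$. On the line $s=1$ it preserves the spin structure, and pulls back the local system and the orientation by $\phi_1$. By the last sentence of Proposition \ref{package}, we may then change the path of almost complex structures back to the one used in (iii). We include this step when choosing $\nu$.

The result is $C(H_0)$ with the variables $z'$ transformed by the monodromy $g$ of $\phi_1$, and with parity reversed if $\det g=-1$. By Lemmas \ref{cone} and \ref{comp}, $\kappa(C(H))=\det(g)[\cO_{\Gamma_g}]$, after replacing $g$ by $g^{-1}$ if our conventions require it. Compare this with \eqref{const}.

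So far both relations hold modulo $[\cO_Z]$. The variety $Z_\C$ has pure dimension $2n-1>n$, while $\Delta_\C$ and $(\Gamma_g)_\C$ have dimension $n$. Taking lengths at a generic point of $Z_\C$ shows that the multiple of $[\cO_Z]$ is zero. This proves the statements about $G_0(Z)$.

The Riemann--Roch homomorphism $G_0(Z_\C)\to CH_*(Z_\C)_\Q$ takes the structure sheaf of a subvariety to its cycle plus terms of lower dimension \cite[Theorem 18.3]{Fu}. Hence, in cases (i) and (ii) respectively,
\begin{equation}\label{chow}
[\Delta]=0,\qquad[\Gamma_g]=\det(g)[\Delta]\qquad\text{in }CH_n(Z_\C)_\Q.
\end{equation}
Let $F=W^{-1}(c)$ be smooth, and intersect with the Cartier divisor $F\times F=\{W(z)=c\}\subset Z_\C$. We get the same relations between the diagonal of $F$ and the graph of $g|_F$ in $CH_{n-1}(F\times F)_\Q$, and hence in cohomology. Evaluating them on $\xi\times\eta$, for $\xi,\eta\in H_{n-1}(F,\Z)$, gives $\xi\cdot\eta=0$ in case (i) and $g_*\xi\cdot\eta=\det(g)\,\xi\cdot\eta$ in case (ii).
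\end{proof}

\section{Examples: tori in $\R^{2n}$ and toric fibres}\label{ex}

Varieties are now complex, and Chow groups have rational coefficients. The following observation is part of the method of \cite{BS}.

\begin{lem}\label{forms}
Let $U$ be a smooth quasi-projective variety of pure dimension $d\geq1$. Suppose that $[\Delta_U]\in CH_d(U\times U)$ is a combination of subvarieties each of which has image of dimension less than $d$ in one of the two factors. Then a smooth projective compactification $\bar U$ has no nonzero holomorphic $d$-form.
\end{lem}

\begin{proof}
By the localization sequence for Chow groups, $[\Delta_{\bar U}]$ is also such a combination. For a holomorphic $d$-form $\eta$, the form $p_1^*\eta\wedge p_2^*\bar\eta$ vanishes on each of these subvarieties. So $\int_{\bar U}\eta\wedge\bar\eta=0$, and $\eta=0$.
\end{proof}

\vspace{.1in}
\noindent{\bf Monotone tori in $\R^{2n}$.}\
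If the potential of a monotone torus has a critical point over some field, then the Floer homology with the corresponding local system is nonzero \cite[Section 3.3]{BC}, \cite[Section 2.2]{ASW}. A torus in $\R^{2n}$ is displaceable, so its potential has no critical point. In particular $W\neq0$. The Maslov class is defined on $\Lambda$, is even, and equals 2 on each exponent of $W$. In a suitable basis of $\Lambda$ we therefore have $W=xf(y)$, with $y\in T:=(\C^*)^{n-1}$.

\begin{proof}[Proof of Theorem \ref{flat}]
A common zero of $f$ and $df$ would give a critical point of $W$. So $V$ is smooth and reduced. We may assume that it is nonempty.

Put $s=x'/x$. Then $Z_\C=\C^*\times Z'$ and $\Delta=\C^*\times\Delta'$, where
\[
Z'=\{(y,y',s)\in T\times T\times\C^*\mid f(y)=sf(y')\},\qquad\Delta'=\{y=y',\ s=1\}.
\]
Restricting \eqref{chow} to $x=1$ gives $[\Delta']=0$ in $CH_{n-1}(Z')$.

Let $B\subset T\times T\times\bP^1$ be the closure of $Z'$. It is the blow-up of $T\times T$ along $V\times V$, with exceptional divisor $E=V\times V\times\bP^1$. The complement of $Z'$ in $B$ consists of
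\[
D_0=V\times T\times\{0\}\qquad\text{and}\qquad D_\infty=T\times V\times\{\infty\}.
\]
The variety $\Delta'$ is closed in $B$. By localization, its class in $CH_{n-1}(B)$ comes from $D_0\cup D_\infty$. Since $T$ is open in an affine space of dimension $n-1$, the pull-back $CH_0(V)\to CH_{n-1}(V\times T)$ is onto. So there are $0$-cycles $\alpha,\beta$ on $V$ with
\[
[\Delta']=\alpha\times[T]\times\{0\}+[T]\times\beta\times\{\infty\}\quad\text{in }CH_{n-1}(B).
\]
Intersect this with $E$ and push forward along the proper map $E\to V\times V$. The divisor $E$ is defined by $f(y')$ where $s\neq\infty$, and by $f(y)$ where $s\neq0$. So the three terms become $[\Delta_V]$, $\alpha\times[V]$ and $[V]\times\beta$. This is \eqref{dec}.

For $n=2$ the set $V$ is finite, and \eqref{dec} says that $\delta_{ij}=\alpha_i+\beta_j$ for all $i,j\in V$. If $i\neq j$, then $\delta_{ii}+\delta_{jj}-\delta_{ij}-\delta_{ji}$ would equal both 2 and 0. So $V$ has at most one point. For $n\geq3$, apply Lemma \ref{forms} to $V$.
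\end{proof}

\vspace{.1in}
\noindent{\bf Newton polytopes.}\
The hypothesis of Theorem \ref{newton} produces a holomorphic form on the general fibre, however degenerate $W$ is at infinity.

\begin{proof}[Proof of Theorem \ref{newton}]
Choose a smooth projective compactification $Y$ of $(\C^*)^n$ on which $W$ extends to a morphism to $\bP^1$. Let $\Omega=d\log z_1\wedge\dots\wedge d\log z_n$. We claim that $W$ has a pole along every prime divisor $E$ along which $\Omega$ has one.

Let $v(\gamma)$ be the order of $z^\gamma$ along $E$. If $v=0$, then $\Omega$ is regular along $E$. Otherwise choose the coordinates so that $z_1$ has order $k\neq0$ and $z_2,\dots,z_n$ have order 0. Then $\Omega$ has at most a simple pole along $E$, with residue $k\,d\log z_2\wedge\dots\wedge d\log z_n|_E$. If this residue is nonzero, then $z_2,\dots,z_n$ are algebraically independent on $E$. So the monomials of $W$ of lowest order cannot cancel, and the order of $W$ along $E$ is the minimum of $v$ on the Newton polytope. This minimum is negative, because the origin is an interior point. The claim follows.

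For general $c\in\C$, the fibre $\bar F\subset Y$ over $c$ is a smooth compactification of $F=W^{-1}(c)$. By the claim it misses the poles of $\Omega$. So the residue of $\Omega/(W-c)$ is a nonzero holomorphic $(n-1)$-form on $\bar F$. If $L$ were displaceable, then $[\Delta_F]=0$ by the proof of Theorem \ref{main}, which contradicts Lemma \ref{forms}.
\end{proof}

\begin{exam}
The hypothesis does not force $W$ to have a complex critical point. Let
\[
W=y+2(x+x^{-1})+(x-x^{-1})^2y^{-1}.
\]
Its Newton polygon has vertices $(0,1)$ and $(\pm2,-1)$. The equation $\partial_yW=0$ gives $y=\pm(x-x^{-1})$, and then $x\partial_xW$ equals $4x$ or $-4x^{-1}$.
\end{exam}

\vspace{.1in}
\noindent{\bf Toric fibres.}\
Let $X$ be a toric Fano manifold with any toric K\"ahler form, and $L$ the fibre over an interior point of the moment polytope. Identify $\Lambda$ with the lattice of the fan. Let $v_i$ be the primitive inward normals of the facets, and $\ell_i$ the affine distances from the point to the facets.

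We recall the results of Cho and Oh \cite{CO} for the standard complex structure. In a suitable normalization, a holomorphic disc which meets the toric divisors with multiplicities $m_i\geq0$ has area $\sum m_i\ell_i$ and Maslov index $2\sum m_i$. For each $i$ there is one disc of Maslov index 2 through each point of $L$, with boundary class $v_i$. These discs are regular and count with the same sign.

Let $a=\min\ell_i$. A nonconstant sphere that meets $L$ also has area $\sum m_i\ell_i$, and $\sum m_iv_i=0$, so its area is at least $2a$. All nonconstant spheres have positive Chern number. Thus $L$ is admissible, and
\[
W=\pm\sum_{\ell_i=a}z^{v_i}.
\]

\begin{prop}\label{simplex}
Suppose that the facets at distance $a$ have normals $v_1,\dots,v_n$ which form a basis of $\Lambda\otimes\Q$. Suppose that $\Lambda$ contains a vector $\gamma=\sum c_iv_i$ such that none of $c_1,\dots,c_n$ and $\sum c_i$ is an integer. Then $L$ is not displaceable.
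\end{prop}

\begin{proof}
The functions $x_i=z^{v_i}$ make the smooth fibre $F=\{\sum z^{v_i}=1\}$ a finite unramified abelian cover of
\[
U=\{x\in(\C^*)^n\mid x_1+\dots+x_n=1\}.
\]
This is the complement of $n+1$ hyperplanes in general position in $\bP^{n-1}$, and $\chi(U)=(-1)^{n-1}$. The function $z^\gamma=\prod x_i^{c_i}$ determines a rank one summand $\mathcal L$ of the direct image of $\C_F$. Up to inversion, its monodromies around the hyperplanes are $e^{2\pi\sqrt{-1}c_i}$ and $e^{-2\pi\sqrt{-1}\sum c_i}$. None of them is 1.

Since the hyperplanes have normal crossings, it follows that $H_c^*(U,\mathcal L)\to H^*(U,\mathcal L)$ is an isomorphism. As $U$ is smooth and affine, both sides are concentrated in degree $n-1$, and so have dimension $|\chi(U)|=1$. Hence $H_c^{n-1}(F,\C)\to H^{n-1}(F,\C)$ is nonzero. By Poincar\'e duality the intersection form of $F$ is nonzero, and Theorem \ref{main}(i) applies.
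\end{proof}

\begin{proof}[Proof of Theorem \ref{toric}]
Let $e_1,\dots,e_{k+1}$ be the standard basis of $\Z^{k+1}$, and put
\[
u_k=\tfrac1k(e_1+\dots+e_{k+1}),\qquad\Lambda_k=\Z^{k+1}+\Z u_k.
\]
For $b>1$ the polytope
\[
\{p\in\R^{k+1}\mid p_i\geq0,\ \ 1\leq\langle u_k,p\rangle\leq b\}
\]
is Delzant with respect to $\Lambda_k$, with normals $e_i$ and $\pm u_k$. It defines $X_k$. The primitive relations $\sum e_i=ku_k$ and $u_k+(-u_k)=0$ have degrees 1 and 2, so $X_k$ is Fano.

Fix $b>15/2$ and let $3<a<2b/5$. Let $L_k\subset X_k$ be the fibre over $(a,\dots,a)$, for $k=2,3$. Its distances to the facets are $a$, taken $k+1$ times, together with
\[
(1+\tfrac1k)a-1>a\qquad\text{and}\qquad b-(1+\tfrac1k)a>a.
\]
So the nearest facets of $L=L_2\times L_3$ have as normals the seven vectors $e_i$ of the two factors. The vector $\gamma=u_2+u_3\in\Lambda_2\oplus\Lambda_3$ has coefficients
\[
(\tfrac12,\tfrac12,\tfrac12,\tfrac13,\tfrac13,\tfrac13,\tfrac13),\qquad\text{with sum }\tfrac{17}6 .
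\]
By Proposition \ref{simplex}, $L$ is not displaceable.

Now let $K$ be a field, and consider $\sum\lambda_iz^{v_i}$, where the $v_i$ are these seven normals and $\lambda_i\in K^*$. At a critical point we would have
\[
\sum\lambda_iz^{v_i}\,v_i=0\quad\text{in }(\Lambda_2\oplus\Lambda_3)\otimes K.
\]
This gives a nontrivial relation among the $e_i$ in each of the two summands. But $\Z^{k+1}$ has index $k$ in $\Lambda_k$, so the $e_i$ are independent in $\Lambda_k\otimes K$ unless the characteristic of $K$ divides $k$. It cannot divide both 2 and 3. So there is no critical point.

Since the seven normals span $\Lambda\otimes\Q$, the leading term equation of \cite{FOOO2} is the critical point equation of the leading potential. Finally, the Floer differential from $H^1(L)$ to the span of the unit is the logarithmic derivative of the full potential \cite{CO}. Its term of lowest order is nonzero for every local system. So the unit is a boundary, and Floer homology vanishes.
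\end{proof}

\vspace{.1in}
\noindent{\bf Final discussion.}\
Our conditions are necessary ones, and we do not claim that they are sufficient. Three questions seem natural.

\begin{ques}
The class $[\cO_\Delta]$ becomes zero when $L$ is replaced by $L\times S^1\subset M\times T^*S^1$, because the diagonal of $\C^*$ is a principal divisor. Are the tori of Theorem \ref{toric} stably displaceable?
\end{ques}

\begin{ques}
Which unions of rational curves occur in Theorem \ref{flat} for $n=3$? Must the coefficients of $f$ at the vertices of its Newton polyg, and in higher dimensions of its Newton polytope, be $\pm1$?
\end{ques}

\begin{ques}
Augustynowicz, Smith and Wornbard \cite{ASW} conjecture that a finite $\cH_L$ embeds either in $GL(n-1,\Z)$ or in a product $S_{n_1}\times\dots\times S_{n_k}$ of symmetric groups with $\sum(n_j-1)=n$. Does this follow from Theorem \ref{main}(ii) together with the triviality of the action on the critical locus?
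\end{ques}

\begin{thebibliography}{99}
\bibitem{AK} M. Abouzaid and T. Kragh, {\em Simple homotopy equivalence of nearby Lagrangians}, Acta Math. 220 (2018).
\bibitem{ABM} M. Abreu, M. S. Borman and D. McDuff, {\em Displacing Lagrangian toric fibers by extended probes}, Algebr. Geom. Topol. 14 (2014).
\bibitem{ASW} M. Augustynowicz, J. Smith and J. Wornbard, {\em Homological Lagrangian monodromy for some monotone tori}, arXiv:2201.10507.
\bibitem{Au} D. Auroux, {\em Infinitely many monotone Lagrangian tori in $\R^6$}, Invent. Math. 201 (2015).
\bibitem{BC} P. Biran and O. Cornea, {\em Lagrangian topology and enumerative geometry}, Geom. Topol. 16 (2012).
\bibitem{BS} S. Bloch and V. Srinivas, {\em Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem{C1} Yu. Chekanov, {\em Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. 223 (1996).
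\bibitem{C2} Yu. Chekanov, {\em Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. 95 (1998).
\bibitem{CHL} C.-H. Cho, H. Hong and S.-C. Lau, {\em Localized mirror functor constructed from a Lagrangian torus}, J. Geom. Phys. 136 (2019).
\bibitem{CO} C.-H. Cho and Y.-G. Oh, {\em Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).
\bibitem{Ei} D. Eisenbud, {\em Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).
\bibitem{Fl} A. Floer, {\em Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989).
\bibitem{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, {\em Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, {\em Lagrangian Floer theory on compact toric manifolds II: bulk deformations}, Selecta Math. 17 (2011).
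\bibitem{Fu} W. Fulton, {\em Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{La} L. Lazzarini, {\em Relative frames on $J$-holomorphic curves}, J. Fixed Point Theory Appl. 9 (2011).
\bibitem{Mc} D. McDuff, {\em Displacing Lagrangian toric fibers via probes}, Proc. Sympos. Pure Math. 82 (2011).
\bibitem{O1} Y.-G. Oh, {\em Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993); Addendum, ibid. 48 (1995).
\bibitem{O2} Y.-G. Oh, {\em Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings}, Int. Math. Res. Not. (1996).
\bibitem{Su} M. Sullivan, {\em $K$-theoretic invariants for Floer homology}, Geom. Funct. Anal. 12 (2002).
\bibitem{TV} D. Tonkonog and R. Vianna, {\em Low-area Floer theory and non-displaceability}, J. Symplectic Geom. 16 (2018).
\bibitem{We} C. Weibel, {\em The $K$-book}, Grad. Stud. Math. 145, AMS, 2013.
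\bibitem{Y} M.-L. Yau, {\em Monodromy and isotopy of monotone Lagrangian tori}, Math. Res. Lett. 16 (2009).
\end{thebibliography}

\end{document}
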